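# Turing determinacy implies Lebesgue measurability, the Baire property and the perfect set property

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove in ZF that Turing determinacy implies that every set of reals is Lebesgue measurable, has the Baire property and has the perfect set property. It also implies that every relation on the reals can be uniformized off a null set and off a meager set. This answers questions of Sami and of Hamel, Horowitz and Shelah. We also prove in ZF + DC that if all Turing invariant sets are Lebesgue measurable, or all have the Baire property, then the same holds for all sets of reals.

## 1. Introduction

*Turing determinacy* (TD) states that every Turing invariant set of reals contains, or is disjoint from, a cone $\{x:x\ge_T z\}$. Call a set *cofinal* if it meets every cone. Then TD says that every cofinal invariant set contains a cone.

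Martin [Ma] proved that AD implies TD, and the converse is an old open problem. It has not even been known whether TD implies any of the three classical regularity properties. The question goes back to Sami [Sa] and is posed in [HHS, Questions 3 and 4]. Peng, Wu and Yu [PWY] describe it as long-standing even over ZF + DC. The best previous results were the following.

* Woodin proved, assuming dependent choice, that TD implies AD if $V=L(\mathbb R)$, and that TD implies the determinacy of Suslin sets (see [Wo]).
* Sami [Sa] proved that under TD every uncountable set of reals has the cardinality of the continuum. Peng and Yu [PY] proved that TD implies $\mathrm{CC}_{\mathbb R}$, countable choice for sets of reals.
* Hamel, Horowitz and Shelah [HHS] proved that the perfect set property for Turing invariant sets implies it for all sets.
* The three regularity properties follow from *strong* Turing determinacy (sTD), which says that every cofinal set, invariant or not, contains a pointed perfect set. See [PWY], where the result is credited to Woodin. It is not known whether TD implies sTD.

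We prove that TD alone suffices.

**Theorem A** (ZF + TD).

1. *Every set of reals is Lebesgue measurable and has the Baire property.*
2. *If $R\subseteq 2^\omega\times2^\omega$ has all vertical sections nonempty, there is a Borel function $h$ with $(c,h(c))\in R$ for all $c$ outside a null set. The same holds with "meager" in place of "null".*
3. *Let $\mathcal F$ be any family of closed subsets of a Polish space. A set that cannot be covered by countably many members of $\mathcal F$ has an analytic subset that cannot be so covered. In particular, every uncountable set of reals has a perfect subset.*

**Corollary B** (ZF + TD).

1. *Every subset of $\omega^\omega$ is contained in a $\sigma$-compact set or contains a superperfect set.*
2. *If $G$ is an open graph on a Polish space, every subset of the space is a countable union of $G$-independent sets or contains a perfect $G$-clique.*
3. *The Hausdorff dimension of any $A\subseteq\mathbb R^d$ is the supremum of the Hausdorff dimensions of its compact subsets. The same holds for packing dimension.*
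4. *Every order-preserving map of the Turing degrees is constant on a cone or above the identity on a cone.*

Item 3 was known under sTD [PWY]. Item 4 is the order-preserving case of Part I of Martin's conjecture, which Lutz and Siskind [LS] proved under AD + $\mathrm{DC}_{\mathbb R}$. We obtain it through a theorem of Yu [Yu].

The same method answers [HHS, Question 2] for measure and category.

**Theorem C** (ZF + DC). *Let $E$ be an analytic equivalence relation on $2^\omega$ with countable classes, for example Turing equivalence. If every $E$-invariant set is Lebesgue measurable, then every set of reals is. The same holds for the Baire property.*

We do not settle whether TD implies AD or sTD.

**The main idea.** To each Turing degree we attach, in a Borel way, a countable family $\mathcal Z(x)$ of sequences of reals. In every cone, two things happen.

* Almost every sequence belongs to some $\mathcal Z(x)$.
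* Almost every sequence shares a term with *every* member of some $\mathcal Z(x)$.

If $A$ and its complement both have full outer measure, we can take a sequence of the first kind inside $A$ and one of the second kind outside $A$. So the invariant statement "some member of $\mathcal Z(x)$ has all its terms in $A$" is cofinally true and cofinally false.

## 2. Conventions and standard facts

We work in ZF + $\mathrm{CC}_{\mathbb R}$, which follows from ZF + TD by [PY]. In this theory every Borel set has a code, and the null sets and the meager sets form $\sigma$-ideals.

We freely use classical theorems about Borel and analytic sets [Ke]. They need no further choice. Kondô's theorem, that every coanalytic relation is uniformized by a function, is provable in ZF. The other theorems we quote about such sets say that for every code there is a code with some $\Pi^1_2$ property. They therefore transfer from $L[\text{code}]$ by Shoenfield absoluteness.

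Let $C=2^\omega$, with the coin-tossing measure $\lambda$. We identify $C^\omega$ with $C$ by a recursive rearrangement of bits. A *box* is the set of points extending a given finite assignment of bits.

We treat measure and category together. *Small* means null in the measure case and meager in the category case. A set is

* *positive* if it is not small;
* *large* if its complement is small;
* *measurable* if it differs from a Borel set by a small set;
* *thick* if it meets every positive Borel set.

Analytic sets are measurable. Hence a thick analytic set is large, and a thick set meets every positive analytic set.

**(F1)** *A nonempty family of Borel sets that is closed under countable unions has a member containing every other member modulo a small set.*

For measure, take a member of maximal measure. For category, choose a member comeager in $U$ for each box $U$ that admits one, and take the union.

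**(F2)** *For every positive Borel $Q\subseteq C$ there is a Borel injection $\iota:C\to C$ such that $\iota^{-1}(Q)$ is large, and a set $X$ is small if and only if $\iota[X]$ is small.*

For measure, apply the isomorphism theorem to the normalized restriction of $\lambda$ to $Q$. For category, put $\iota(c)=\tau^\frown c$, where $Q$ is comeager in the cylinder $[\tau]$.

**Lemma 2.1.** *If some subset of $C$ is not measurable, there is $A\subseteq C$ such that $A$ and $C\setminus A$ are both thick.*

*Proof.* Let $B$ be nonmeasurable. By (F1), take Borel sets $B_0\subseteq B$ and $B_1\subseteq C\setminus B$ that are maximal modulo small sets. Then $Q=C\setminus(B_0\cup B_1)$ is positive, and each positive Borel subset of $Q$ meets both $B$ and its complement. Put $A=\iota^{-1}(B)$, with $\iota$ as in (F2). ∎

Let $N(x)$ be the set of reals arithmetic in $x$, and let $M(x)=N(x^{(\omega)})$. Both depend only on the Turing degree of $x$. Fix an enumeration $(\nu_i(x))_{i<\omega}$ of $N(x)$ that is uniformly computable from $x^{(\omega)}$. The Borel functions $\mu_i(x)=\nu_i(x^{(\omega)})$ then enumerate $M(x)$.

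A subset of $C$ is *$x$-arithmetic* if it is $\Sigma^0_n(x)$ for some $n$. A *$u$-basic* set is

* in the measure case, a $\Pi^0_1(u)$ class of positive measure;
* in the category case, a set $U\cap\bigcap_nD_n$, where $U$ is a box and the $D_n$ are dense and uniformly $\Sigma^0_1(u)$.

Being an index of a $u$-basic set is an arithmetic predicate relative to $u$, and so is membership in that set.

**(F3)** *Every positive Borel set contains a $u$-basic set for some $u$. Every positive $x$-arithmetic set contains an $x^{(n)}$-basic set for some $n$. Every $u$-basic set has a member computable from $u'$. Consequently every positive $x$-arithmetic set meets $N(x)$.*

The second assertion is effective inner regularity in the measure case [DH, §6.8]. In the category case it is the forcing theorem for arithmetic Cohen forcing.

## 3. Two large sets of sequences

This section does not use TD. Call $Z\subseteq C$ *$x$-thick* if $Z\cap N(x)$ meets every positive $x$-arithmetic set. For $P\subseteq C^\omega$ and a finite sequence $\bar c$ of reals, write $P_{\bar c}=\{t:\bar c^\frown t\in P\}$.

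**Lemma 3.1.** *Let $P\subseteq C^\omega$ be $x$-basic and let $Z_0,Z_1,\dots$ be $x$-thick. Then there is $(c_k)_k\in P$ with $c_k\in Z_k\cap N(x)$ for all $k$. If the relation $\{(k,c):c\in Z_k\}$ is $x^{(\omega)}$-arithmetic, the sequence can be taken in $M(x)$.*

*Proof.* Given $\bar c=(c_0,\dots,c_{k-1})\in N(x)^k$, we define a positive $x$-arithmetic set $K$. We then let $c_k=\nu_i(x)$ for the least $i$ with $\nu_i(x)\in K\cap Z_k$.

*Measure.* We maintain $\lambda(P_{\bar c})>0$. Put
$$K=\{c:\lambda(P_{\bar c^\frown c})>0\}.$$
This set is $\Sigma^0_2(x\oplus\bar c)$, and it is positive by Fubini's theorem. Every initial segment of the resulting sequence extends to a member of $P$. Since $P$ is closed, the sequence lies in $P$.

*Category.* Write $P=U_0\cap\bigcap_nD_n$. Call $\bar c$ *good* if every $(D_n)_{\bar c}$ is dense. At stage $k$ we have a good $\bar c$ and a box $U_k$ with $(U_k)_{\bar c}\neq\emptyset$. Since $(D_k)_{\bar c}$ is dense, there is a box $U_{k+1}\subseteq U_k\cap D_k$ with $(U_{k+1})_{\bar c}\ne\emptyset$. Take the first such box and put
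$$K=\{c:\bar c^\frown c\text{ is good and }(U_{k+1})_{\bar c^\frown c}\ne\emptyset\}.$$
This set is arithmetic in $x\oplus\bar c$. By the Kuratowski–Ulam theorem it is comeager in a box. The resulting sequence lies in each of the closed sets $U_k$, and hence in $P$.

In both cases $K$ is defined from $x$, $\bar c$ and finite data by an arithmetic formula independent of $k$. Under the additional hypothesis, the recursion on indices is therefore computable from a fixed finite jump of $x^{(\omega)}$. So the sequence is in $M(x)$. ∎

Write $\operatorname{ran}s$ for the set of terms of a sequence $s$, and define
$$\mathcal Z(x)=\{s\in C^\omega: s\in M(x)\text{ and }\operatorname{ran}s\text{ is }x\text{-thick}\}.$$
This is a countable set that depends only on the Turing degree of $x$. By (F3), $\operatorname{ran}s$ is $x$-thick if and only if, for every $n$, every $x^{(n)}$-basic set contains a term of $s$ lying in $N(x)$. Thus the relation $s\in\mathcal Z(x)$ is Borel.

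Say that $t\in C^\omega$ is a *transversal for $x$* if $\operatorname{ran}t\cap\operatorname{ran}s\neq\emptyset$ for every $s\in\mathcal Z(x)$. This relation is also Borel, because the quantifier over $s$ ranges over the $\mu_i(x)$.

**Lemma 3.2.** *Every $x$-basic set $P\subseteq C^\omega$ contains (a) a member of $\mathcal Z(x)$, and (b) a transversal for $x$.*

*Proof.* (a) Split $\omega$ recursively into infinitely many infinite pieces. A sequence $s\in C^\omega$ then becomes a sequence of blocks $r_k\in C^\omega$, with $\operatorname{ran}s=\bigcup_k\operatorname{ran}r_k$. Put
$$Z_k=\{r\in C^\omega:\operatorname{ran}r\text{ meets every }x^{(k)}\text{-basic subset of }C\}.$$
If $Q$ is a positive Borel set, then $(C\setminus Q)^\omega$ is small. Hence $Z_k$ is large. It is also $x$-arithmetic, so it is $x$-thick by (F3). The relation $r\in Z_k$ is $x^{(\omega)}$-arithmetic.

Apply Lemma 3.1, regarding each block as a real. We obtain $s\in P\cap M(x)$ with $r_k\in Z_k\cap N(x)$ for all $k$. Every positive $x$-arithmetic set contains an $x^{(k)}$-basic set for some $k$. It therefore contains a term of $r_k$, and this term lies in $N(x)$. Thus $s\in\mathcal Z(x)$.

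(b) List $\mathcal Z(x)$ as $s^0,s^1,\dots$ and apply Lemma 3.1 with $Z_k=\operatorname{ran}s^k$. ∎

**Proposition 3.3.** *For every real $z$, the following two subsets of $C^\omega$ are large:*
$$W_z=\{s:\exists x\ge_Tz\ \ s\in\mathcal Z(x)\},$$
$$W_z^*=\{t:\exists x\ge_Tz\ \ t\text{ is a transversal for }x\}.$$

*Proof.* Both sets are analytic, so it suffices to show that they are thick. A positive Borel set contains a $u$-basic set $P$ for some $u$. Apply Lemma 3.2 to $P$ and $x=z\oplus u$. ∎

**Proposition 3.4.** *Let $A\subseteq C$, and suppose that $A^\omega$ and $(C\setminus A)^\omega$ are both positive. Then the Turing invariant set*
$$S_A=\{x:\mathcal Z(x)\cap A^\omega\ne\emptyset\}$$
*and its complement are both cofinal.*

*Proof.* Fix $z$. By Proposition 3.3 there is $s\in W_z\cap A^\omega$. Any $x\ge_Tz$ with $s\in\mathcal Z(x)$ belongs to $S_A$.

Likewise there is $t\in W^*_z\cap(C\setminus A)^\omega$. Take $x\ge_Tz$ for which $t$ is a transversal. Every member of $\mathcal Z(x)$ shares a term with $t$, and so has a term outside $A$. Hence $x\notin S_A$. ∎

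**Remark 3.5.** Under DC, if $A$ is thick then so is $A^\omega$. To see this, run the recursion of Lemma 3.1, choosing any $c_k\in K\cap A$ at each step. This is possible because $K$ is always a positive Borel set. Thus Lemma 2.1 and Proposition 3.4 already prove Theorem A(1) in ZF + DC + TD.

## 4. Measurability without dependent choice

We now derive the conclusion of Remark 3.5 from TD. The idea of replacing dependent choice by lowness and jump inversion comes from [PWY].

Given a real $z$, let $U_e^\sigma$ be the clopen set enumerated by the $e$-th machine in $|\sigma|$ steps with oracle $z\oplus\sigma$. These sets increase with the finite string $\sigma$. The sets $U_e^g=\bigcup_nU_e^{g\restriction n}$ list the $\Sigma^0_1(z\oplus g)$ classes.

**Lemma 4.1.** *For all $z,a\in C$ there is $x\ge_Tz$ such that $a\le_Tx'$ and every $\Pi^0_1(x)$ class containing $a$ has a $\Pi^0_1(z)$ subclass containing $a$.*

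*Proof.* Call $\tau\supseteq\sigma$ an *$e$-extension* of $\sigma$ if $\tau(\langle i,j\rangle)=a(i)$ whenever $i<e$ and $|\sigma|\le\langle i,j\rangle<|\tau|$. Start with $\sigma_0=\emptyset$. Given $\sigma_e$, put
$$V_e=\bigcup\{U_e^\tau:\tau\text{ is an }e\text{-extension of }\sigma_e\}.$$
This set is $\Sigma^0_1(z)$, since its definition uses only finitely many bits of $a$. Let $\sigma_{e+1}$ be a proper $e$-extension of $\sigma_e$, chosen so that $a\in U_e^{\sigma_{e+1}}$ if $a\in V_e$.

Put $g=\bigcup_e\sigma_e$ and $x=z\oplus g$. Then $a(i)=\lim_jg(\langle i,j\rangle)$, so $a\le_Tx'$. Every sufficiently long initial segment of $g$ is an $e$-extension of $\sigma_e$, so $U_e^g\subseteq V_e$. If $a\notin U_e^g$, then by construction $a\in C\setminus V_e\subseteq C\setminus U_e^g$. ∎

Call a family of closed sets *hereditary* if it contains the closed subsets of its members.

**Lemma 4.2** (TD). *Let $\mathcal F$ be a hereditary family of closed subsets of $C$, and suppose that $A\subseteq C$ cannot be covered by countably many members of $\mathcal F$. Then for all $x$ in a cone there is $a\in A$ such that $a\le_Tx'$ and $a$ lies in no $\Pi^0_1(x)$ member of $\mathcal F$.*

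*Proof.* The set of such $x$ is invariant, so it suffices to show that it is cofinal. Given $z$, take $a\in A$ outside all $\Pi^0_1(z)$ members of $\mathcal F$ and apply Lemma 4.1. ∎

**Lemma 4.3** (TD). *If $A\subseteq C$ is thick, then $A^\omega$ is thick.*

*Proof.* We show that the invariant set
$$Y=\{x:A\cap N(x)\text{ meets every }x\text{-basic subset of }C\}$$
contains a cone. This suffices. If $x$ is in that cone, so is every $x^{(n)}$, and therefore $A$ is $x$-thick by (F3). By Lemma 3.1, $A^\omega$ then meets every $x$-basic subset of $C^\omega$. Every positive Borel set contains an $x$-basic set for some $x$ in the cone.

*Category.* For each box $U$, apply Lemma 4.2 to the nonmeager set $A\cap U$ and the family of closed nowhere dense sets. By $\mathrm{CC}_{\mathbb R}$, the resulting cones contain a common cone. For $x$ in that cone, each box contains a point of $A\cap N(x)$ lying in all dense $\Sigma^0_1(x)$ sets. So $x\in Y$.

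*Measure.* We show that $Y$ is cofinal, adapting a tree construction from [BLS]. Fix $z$. Call $\sigma$ *$n$-stable* if
$$\lambda(U_e^\tau\setminus U_e^\sigma)\le4^{-n}\quad\text{for all }\tau\supseteq\sigma\text{ and all }e\le n.$$
Every string has an $n$-stable extension, because $\sum_{e\le n}\lambda(U_e^\sigma)$ is bounded. Stability is $\Pi^0_1(z)$. So, computably in $z'$, we can choose strings $\sigma_\rho$ for $\rho\in2^{<\omega}$ such that $\sigma_\rho$ is $|\rho|$-stable and $\sigma_{\rho^\frown i}\supseteq\sigma_\rho{}^\frown i$.

For $|\rho|=n\ge e$, put $V_{e,\rho}=\bigcup_{\eta\supseteq\rho}U_e^{\sigma_\eta}$. Summing over the levels of the tree gives
$$\lambda(V_{e,\rho})\le\lambda(U_e^{\sigma_\rho})+\sum_{k\ge n}2^{k+1-n}4^{-k}=\lambda(U_e^{\sigma_\rho})+4^{1-n}.\tag{1}$$
By thickness and $\mathrm{CC}_{\mathbb R}$, there is a sequence of members of $A$ that has a term outside each $V_{e,\rho}$ of measure less than $1$. Let the real $a$ code this sequence. Put $g=\bigcup_n\sigma_{a\restriction n}$ and $x=z\oplus g$. Then $a\le_Tg\oplus z'$, so all terms of the sequence lie in $N(x)$.

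Suppose $\lambda(U_e^g)<1$. For large $n$, inequality (1) gives $\lambda(V_{e,a\restriction n})<1$. Since $U_e^g\subseteq V_{e,a\restriction n}$, some term of the sequence lies outside $U_e^g$. Hence $x\in Y$. ∎

**Proof of Theorem A(1).** Suppose some set is not measurable. By Lemma 2.1 there is $A$ such that $A$ and $C\setminus A$ are thick. By Lemma 4.3, $A^\omega$ and $(C\setminus A)^\omega$ are thick, hence positive. Proposition 3.4 now contradicts TD. ∎

## 5. Uniformization

Assume TD. All sets are now measurable. By $\mathrm{CC}_{\mathbb R}$, every function from a positive set into $C$ therefore agrees with a Borel function on a positive Borel set. It is then continuous on some basic set.

**Proof of Theorem A(2).** Let $R\subseteq C\times C$ have nonempty sections.

*Step 1. For every $z$ there is $s\in C^\omega$ such that, for every $w\in C$, some $x\ge_Tz$ satisfies $s\in\mathcal Z(x)$ and $w\in M(x)$.*

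The set $B$ of pairs $(s,w)$ with no such $x$ is coanalytic. If the claim fails, Kondô's theorem gives a total function $f$ with $(s,f(s))\in B$ for all $s$. Take a basic set $P$ on which $f$ is continuous. Choose $x\ge_Tz$ such that $P$ is $x$-basic and $f(s)\le_Ts\oplus x$ for all $s\in P$. Lemma 3.2(a) gives $s\in P\cap\mathcal Z(x)$. Then $f(s)\in M(x)$, contradicting $(s,f(s))\in B$.

*Step 2. For all $x$ in a cone,*
$$\exists s\in\mathcal Z(x)\ \forall n\ \exists w\in M(x)\quad(s_n,w)\in R.\tag{2}$$

Given $z$, take $s$ from Step 1. By $\mathrm{CC}_{\mathbb R}$, choose $w_n$ with $(s_n,w_n)\in R$ for each $n$, and apply Step 1 to $w=\bigoplus_nw_n$. This shows that (2) holds cofinally. It is an invariant property of $x$, so it holds on a cone. Let $z_0$ be a base of this cone.

*Step 3. The relation $R$ has a Borel uniformization on some positive Borel set.*

By Kondô's theorem there is a function $t\mapsto x(t)$ on the large set $W^*_{z_0}$ such that $x(t)\ge_Tz_0$ and $t$ is a transversal for $x(t)$. Then $t$ shares a term with a sequence witnessing (2) for $x(t)$. So there are $k,i<\omega$ with
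$$(t_k,\mu_i(x(t)))\in R.$$
Some fixed pair $(k,i)$ works on a positive set of $t$. By Theorem A(1), it works on a positive Borel set $Q$.

The projection $Q'=\{t_k:t\in Q\}$ is positive. Kondô's theorem gives a function $c\mapsto t(c)$ from $Q'$ to $Q$ with $t(c)_k=c$. Now $c\mapsto\mu_i(x(t(c)))$ uniformizes $R$ on $Q'$, and it is Borel on a positive Borel subset of $Q'$.

*Step 4. Exhaustion.*

Apply Step 3 to the relations $\{(c,w):(\iota(c),w)\in R\}$, with $\iota$ as in (F2). This shows that every positive Borel set has a positive Borel subset on which $R$ has a Borel uniformization. The Borel sets on which $R$ has a Borel uniformization are closed under countable unions. By (F1), one of them is large. ∎

By the usual isomorphism theorems, Theorem A(1) and (2) extend to arbitrary Polish spaces and arbitrary Borel probability measures. The countably many isolated points or atoms are handled by $\mathrm{CC}_{\mathbb R}$.

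## 6. Closed covers and perfect sets

**Proof of Theorem A(3).** We may assume that the space is $C$. Indeed, any nonempty Polish space is the image of a $G_\delta$ subset of $C$ under a continuous map $\pi$. We replace the given set by its preimage, and each $F\in\mathcal F$ by the closure in $C$ of $\pi^{-1}(F)$. We may also assume that $\mathcal F$ is hereditary.

Suppose that $A\subseteq C$ cannot be covered by countably many members of $\mathcal F$. Let $z$ be a base of the cone given by Lemma 4.2. Give $D=N(z)$ the discrete topology, so that $D^\omega$ is a copy of Baire space. For $q\in D^{<\omega}$, let $[q]\subseteq D^\omega$ be the corresponding basic open set. For $\xi\in C^\omega$, put $x_\xi=z\oplus\xi$.

*Forcing the jump.* Let $r\in C^{<\omega}$.

* Say that $r$ *forces the value $1$ at $n$* if the computation $\Phi_n^{x_\xi}(n)$, for $\xi$ extending $r$, halts while consulting only $z$ and the terms of $r$.
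* Say that $r$ *forces the value $0$ at $n$* if $n\notin x_\xi'$ for every $\xi\in C^\omega$ extending $r$.

Say that $r$ *forces* a binary string $\rho$ if it forces the value $\rho(n)$ at each $n<|\rho|$. In that case $\rho\subseteq x_\xi'$ for every $\xi$ extending $r$.

Since $D$ contains all eventually zero reals, every $r\in D^{<\omega}$ has an extension in $D^{<\omega}$ that forces a value at $n$. So the following set is comeager in $D^\omega$:
$$G=\{\xi:\text{every initial segment of }x_\xi'\text{ is forced by an initial segment of }\xi\}.$$

*The analytic set.* Let $X_e$ be the set of $\xi\in D^\omega$ for which $\Phi_e^{x_\xi'}$ is a member of $A$ lying in no $\Pi^0_1(x_\xi)$ member of $\mathcal F$. By the choice of $z$, the sets $X_e$ cover $D^\omega$. They have the Baire property by Theorem A(1). So there are $e$, $p\in D^{<\omega}$, and a dense $G_\delta$ subset $H$ of $[p]$ with $H\subseteq X_e\cap G$.

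The map $a(\xi)=\Phi_e^{x_\xi'}$ is continuous on $H$. Hence $a[H]$ is an analytic subset of $A$.

*Claim. For every $q\in D^{<\omega}$ extending $p$, the closure $F_q$ of $a[H\cap[q]]$ is not in $\mathcal F$.*

Let $T_q$ be the tree of finite initial segments of members of $F_q$. Since $H\subseteq G$ and $H$ is dense in $[p]$,
$$\tau\in T_q\iff\exists\rho\ \big(\tau\subseteq\Phi_e^\rho\text{ and some }r\in D^{<\omega}\text{ extending }q\text{ forces }\rho\big).\tag{3}$$
Fix $\rho$ and $k\geq|q|$. The set of $r\in C^k$ that extend $q$ and force $\rho$ is the intersection of a $\Sigma^0_1(z\oplus q)$ class and a $\Pi^0_1(z\oplus q)$ class, uniformly in $\rho$ and $k$. By compactness, its nonemptiness is a $\Sigma^0_2(z\oplus q)$ property of $(\rho,k)$. If it is nonempty, it has a member computable from $(z\oplus q)'$, and this member lies in $D^k$. Thus (3) shows that $T_q$ is arithmetic in $z$. Coded as a real, $T_q$ belongs to $D$.

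Take $\xi\in H$ extending $q^\frown\langle T_q\rangle$. Then $F_q$ is a $\Pi^0_1(x_\xi)$ class containing $a(\xi)$. Since $\xi\in X_e$, we have $F_q\notin\mathcal F$. This proves the claim.

Suppose that countably many members of $\mathcal F$ cover $a[H]$. By the Baire category theorem in $H$, one of them contains $a[H\cap[q]]$ for some $q\supseteq p$. It then contains $F_q$, contradicting the claim.

Finally, take $\mathcal F$ to be the family of singletons. Every uncountable set of reals then has an uncountable analytic subset, and hence a perfect subset. ∎

**Proof of Corollary B.**

(1) Apply Theorem A(3) to the compact subsets of $\omega^\omega$. The dichotomy for analytic sets is the Kechris–Saint Raymond theorem [Ke, §21.F].

(2) Since $G$ is open, the closure of an independent set is independent. Apply Theorem A(3) to the closed independent sets. The dichotomy for analytic sets is Feng's theorem [Fe].

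(3) Both dimensions are countably stable, so we may assume $A\subseteq[0,1]^d$. For analytic sets the two assertions are due to Davies [Da] and to Joyce and Preiss [JP], respectively.

Let $\gamma<\dim_PA$. Then $A$ cannot be covered by countably many compact sets of upper box dimension at most $\gamma$. By Theorem A(3), it has an analytic subset of packing dimension at least $\gamma$. Now apply [JP].

Let $0<\gamma<\dim_HA$. By Hawkes's theorem [Ha], fractal percolation with retention probability $2^{-\gamma}$ gives a random compact set $K\subseteq[0,1]^d$ with the following property. For compact $F\subseteq[0,1]^d$, the probability that $K$ meets $F$ is positive if $\dim_HF>\gamma$, and zero if $\dim_HF<\gamma$.

The event $K\cap A\ne\emptyset$ is measurable by Theorem A(1). Suppose it is null. Then some $\sigma$-compact family of compact sets missing $A$ has probability one. The complement of the union of this family is a $G_\delta$ superset of $A$ which $K$ almost surely misses. By [Da], that superset contains a compact set of dimension greater than $\gamma$, a contradiction.

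So the event has positive probability. Theorem A(2) and Lusin's theorem give a compact family $\mathcal K$ of positive probability and a continuous function $h$ on $\mathcal K$ with $h(K)\in K\cap A$. The compact set $h[\mathcal K]\subseteq A$ is met with positive probability, so its Hausdorff dimension is at least $\gamma$.

(4) The main theorem of [Yu] derives this statement in ZF from three hypotheses: $\mathrm{CC}_{\mathbb R}$, the perfect set property, and continuous uniformization of every total relation on some comeager $G_\delta$ set. These hold by [PY] and Theorem A. ∎

## 7. From invariant sets to all sets

In this section we assume ZF + DC, and not TD. Call a Borel map *nonsingular* if preimages of small sets are small. Such a map sends positive Borel sets to positive analytic sets. Hence the preimage of a thick set under a nonsingular map is thick.

For infinite $I\subseteq\omega$, we regard $y\restriction I$ as a member of $C$ through the increasing enumeration of $I$.

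**Lemma 7.1.** *Let $g_k:C\to C$ be nonsingular for each $k<\omega$. There are pairwise disjoint infinite sets $I_k\subseteq\omega$ such that $x\mapsto(g_k(x)\restriction I_k)_k$ is a nonsingular map from $C$ to $C^\omega$.*

*Proof.* Let $k(0),k(1),\dots$ list each natural number infinitely often. We choose $m_0<m_1<\cdots$ recursively and put
$$I_k=\{m_j:k(j)=k\},\qquad b(x)(j)=g_{k(j)}(x)(m_j).$$
The map in the lemma is $b$ followed by a rearrangement of bits, so it suffices to make $b$ nonsingular. For $\sigma\in2^j$, let $B_\sigma=\{x:b(x)\restriction j=\sigma\}$. This set is determined by $m_0,\dots,m_{j-1}$.

*Measure.* If $g$ is nonsingular and $B$ is Borel, the measure $X\mapsto\lambda(B\cap g^{-1}X)$ has a density. Approximating the density in $L^1$ by functions of finitely many bits gives
$$\lim_{m\to\infty}\lambda\{x\in B:g(x)(m)=i\}=\tfrac12\lambda(B)\qquad(i=0,1).$$
So we can choose $m_j$ such that $\lambda(B_{\sigma^\frown i})\le\frac12(1+2^{-j})\lambda(B_\sigma)$ for all $\sigma\in2^j$ and $i<2$. Then $\lambda(b^{-1}X)\le\lambda(X)\prod_j(1+2^{-j})$ for cylinders $X$, and hence for all Borel $X$. The product is finite, so $b$ is nonsingular.

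*Category.* Let $g$ be nonsingular and let $B$ be a nonmeager Borel set. Let $O$ be the union of the cylinders $V$ for which $B\cap g^{-1}V$ is meager. Then $O$ is not dense, since otherwise $B$ would be meager. Take a cylinder $[\tau]$ disjoint from $O$. For every $m\ge|\tau|$ and $i<2$, the set $\{x\in B:g(x)(m)=i\}$ is nonmeager.

Enumerate the cylinders as $U_0,U_1,\dots$. By the preceding paragraph we can choose $m_j$ with the following property: whenever $l\le j$, $\sigma\in2^j$ and $U_l\cap B_\sigma$ is nonmeager, both sets $U_l\cap B_{\sigma^\frown i}$ are nonmeager.

Let $F$ be closed and nowhere dense, and suppose that $b^{-1}F$ is nonmeager. Then it is comeager in some $U_l$. Choose $\sigma\in2^l$ with $U_l\cap B_\sigma$ nonmeager, and $\tau\supseteq\sigma$ with $[\tau]\cap F=\emptyset$. By construction $U_l\cap B_\tau$ is nonmeager. It is disjoint from $b^{-1}F$, a contradiction. ∎

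**Proof of Theorem C.** An analytic set with countable sections is contained in a Borel set with countable sections. So by the Lusin–Novikov theorem there are Borel maps $h_k:C\to C$ with $[x]_E\subseteq\{h_k(x):k<\omega\}$ for all $x$.

For each $k$, apply (F1) to the family of sets $h_k^{-1}(X)$ with $X$ small and Borel. Taking a union over $k$, we obtain a small Borel set $L$ such that $h_k^{-1}(X\setminus L)$ is small for every $k$ and every small $X$. Define
$$g_k(x)=\begin{cases}h_k(x)&\text{if }h_k(x)\notin L,\\ x&\text{otherwise.}\end{cases}$$
Each $g_k$ is nonsingular. Take sets $I_k$ as in Lemma 7.1.

Suppose that some set is not measurable. By Lemma 2.1 and Remark 3.5, there is $A$ such that $A^\omega$ and $(C\setminus A)^\omega$ are thick. Put
$$S=\{y\notin L:\forall k\ \ y\restriction I_k\in A\},\qquad S'=\{x:\forall k\ \ g_k(x)\restriction I_k\notin A\}.$$
The set $S'$ is thick by Lemma 7.1. The set $S$ is thick because $L$ is small and the map $y\mapsto(y\restriction I_k)_k$ is nonsingular, the $I_k$ being disjoint.

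No $x\in S'$ is $E$-equivalent to any $y\in S$. Otherwise $y=h_k(x)$ for some $k$. Since $y\notin L$, we would have $y=g_k(x)$, and $y\restriction I_k$ would lie both inside and outside $A$.

Thus the $E$-saturation of $S$ is an invariant set which is thick and has thick complement. It is not measurable. ∎
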